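\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage,times,amsthm,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ED}{\mathrm{ED}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\code}{\mathrm{code}}
\newcommand{\best}{\mathrm{best}}
\newcommand{\lz}{\mathrm{lz}}
\newcommand{\OO}{\widetilde{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{Streaming $k$-edit approximate pattern matching in almost linear space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized streaming algorithm for $k$-edit approximate pattern matching
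that takes $\OO(k)$ worst-case time per arriving symbol and uses
$\OO\big(k\cdot 2^{O(\sqrt{\log k\log\log n})}\big)$ bits of space on inputs of length $n$.
The space is thus $\OO(k^{1+\eps})$ for every fixed $\eps>0$.
The best previous algorithm, due to Bhattacharya and Kouck\'y, needs $\OO(k^2)$ space and $\OO(k^2)$ time per symbol.
The exponent of $k$ is now optimal, unconditionally for space and under SETH for time.
We also obtain an edit distance sketch of the same size that can be computed in one pass.
Its overhead over $k$ is $k^{o(1)}\log^{O(1)} n$ for $k=\log^{\omega(1)}n$, whereas the
overhead of the sketch of Kouck\'y and Saks is $2^{O(\sqrt{\log n\log\log n})}$.
\end{abstract}

\section{Introduction}

Pattern matching asks for the occurrences of a pattern $P$ in a text $T$.
A \emph{streaming} algorithm reads $P$ and then $T$, one symbol at a time.
It must report each occurrence as soon as it ends, and it is charged for everything it remembers about either string.
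Porat and Porat~\cite{PP09} discovered that polylogarithmic space suffices for exact occurrences.
For occurrences with at most $k$ mismatches, Clifford, Kociumaka and Porat~\cite{CKP19} achieved
$\OO(k)$ space and $\OO(\sqrt k)$ time per symbol.
Here $n$ is an upper bound on $|P|+|T|$, and $\OO(\cdot)$ hides factors polylogarithmic in $n$.

We study the corresponding problem for the edit distance $\ED$, which counts insertions, deletions and substitutions.
In \emph{$k$-edit approximate pattern matching}, after each symbol of the text we must output the least edit distance
between $P$ and a suffix of the text read so far, or $\infty$ if that distance exceeds $k$.
Starikovskaya~\cite{Sta17} gave an algorithm with space $\OO(k^8\sqrt{|P|})$.
Kociumaka, Porat and Starikovskaya~\cite{KPS21} reached $\OO(k^5)$ space and $\OO(k^8)$ amortized time per symbol.
Bhattacharya and Kouck\'y~\cite{BK23b} lowered both bounds to $\OO(k^2)$, and this has remained the best result (see~\cite{Koc26}).
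Kociumaka, Nogler and Wellnitz~\cite{KNW24,KNW26} raised the prospect of space almost linear in $k$.
We achieve it.

\begin{theorem}\label{t-main}
Given $1\le k\le n$, there is a randomized streaming algorithm for $k$-edit approximate pattern matching that uses
\[
\OO\Big(k\cdot 2^{O(\sqrt{\log k\,\log\log n})}\Big)
\]
bits of space and $\OO(k)$ worst-case time per symbol of the pattern and of the text.
With high probability all its answers are correct.
In particular, the space is $\OO(k^{1+\eps})$ for every fixed $\eps>0$.
\end{theorem}

Neither exponent can be lowered.
For $P=0^k$ and a binary text, the answer is the number of ones among the last $k$ symbols.
So the last $k$ answers on the text $u0^k$ determine $u\in\{0,1\}^k$, and $\Omega(k)$ bits are necessary.
Time $\OO(k^{1-\eps})$ per symbol would, for $k=|P|$, refute the randomized Strong Exponential Time Hypothesis (SETH)~\cite{BI15}.

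We do not settle whether space $\OO(k)$ is possible.
Our extra factor originates in the fingerprints of Theorem~\ref{t-finger}, and it cannot be removed there.
Such fingerprints, taken for all thresholds up to $n$, embed edit distance into $\ell_1$
with distortion $O(\log n)$ times their overhead.
A recent preprint~\cite{OAI26} shows that this distortion must be $2^{\Omega(\sqrt{\log n\log\log n})}$.
This is a barrier for our method only, and our proofs do not use it.

We keep the plan of~\cite{BK23b}: cut both strings into blocks, encode each block,
and run the algorithm of~\cite{CKP19} on the encodings.
In~\cite{BK23b} a single edit changes all $\OO(k)$ symbols of an encoding, which is the source of the factor $k^2$.
We construct an encoding in which an edit changes few symbols in expectation,
while the changed symbols still determine the edit distance exactly.
It follows the sketch of Kouck\'y and Saks~\cite{KS24} in decomposing a string at several scales and
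watermarking the grammar of each block with a threshold fingerprint.
That sketch takes its fingerprints from the embedding of Ostrovsky and Rabani~\cite{OR07}.
As a result it is not computed in small space, and its overhead depends on the length of the strings.
Our main technical contribution is a streaming fingerprint whose recursion depth depends on $k$ instead of $n$.
It runs the recursion of~\cite{OR07} on a tree that is balanced by the distance of the string from being periodic, rather than by length.
We also use a simple decomposition rule that needs no lookahead.

\subsection{Related work}

Offline, $k$-edit approximate pattern matching can be solved in time $O(nk)$~\cite{LV89},
and by a recent result of Kociumaka~\cite{Koc26} in time $\OO(n+k^3n/|P|)$.
Theorem~\ref{t-main} matches the former bound up to polylogarithmic factors.
If the pattern is kept in memory, $O(k)$ time per symbol and $O(k)$ extra words are enough~\cite{CJPS12}.
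The one-way communication complexity of the problem is determined in~\cite{KNW24,KNW26}.

Sketches from which an edit distance up to $k$ can be recovered had size
$\OO(k^8)$~\cite{BZ16}, then $\OO(k^3)$~\cite{JNW21}, then $\OO(k^2)$~\cite{KPS21,BK23a},
and finally $k\cdot 2^{O(\sqrt{\log n\log\log n})}$~\cite{KS24}.
The last of these is built in polynomial time and decoded in time $\OO(\min(n^2,k^3n^{o(1)}))$.
Our encoding (Theorem~\ref{t-enc}) improves on it as follows, although unlike~\cite{KS24} we recover only the distance and not the edits.

\begin{corollary}
There is a sketch of $\OO(k\cdot 2^{O(\sqrt{\log k\log\log n})})$ bits, computable in one pass within the same space,
such that with high probability the sketches of two strings determine their edit distance if it is at most $k$,
and otherwise show that it exceeds $k$.
Decoding takes time $\OO(k^2\cdot 2^{O(\sqrt{\log k\log\log n})})$.
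\end{corollary}

Charikar, Geri, Kim and Kuszmaul~\cite{CGKK18} made the distortion of~\cite{OR07} depend on $k$ in place of $n$
for strings without long periodic substrings.
Theorem~\ref{t-finger} needs no such assumption.

\section{Notations and preliminaries}

We work on a word RAM with an integer alphabet of size $n^{O(1)}$.
For an interval $I$ we write $x[I]$ for the substring of $x$ on $I$, and $I+s$ for $I$ shifted by $s$.
An \emph{alignment} of $x$ and $y$ is a set of edits that turns $x$ into $y$.
The remaining symbols are \emph{matched}, and $d$ edits divide them into at most $d+1$ edit-free \emph{stretches}.
Splittings $x=x_1\cdots x_u$ and $y=y_1\cdots y_u$ with the same number of parts are \emph{compatible} if
$\sum_j\ED(x_j,y_j)=\ED(x,y)$. For arbitrary splittings the sum is at least $\ED(x,y)$.
We use that $\ED(uxv,uyv)=\ED(x,y)$.
We also use two consequences of the periodicity lemma~\cite{FW65}.
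Two infinite sequences with periods at most $t$ that agree on $2t$ consecutive positions are equal.
If all length-$2t$ substrings of a string have a period at most $t$, then so does the string.

Increasing $k$ to $\log n$ changes our bounds only by polylogarithmic factors, so we assume $k\ge\log n$.
Throughout, $b$ is the least power of two with $b\ge 2^{\sqrt{\log k\log\log n}}$. Then $b\ge\log n$, and
\begin{equation}\label{e-b}
(\log n)^{O(1+\log_b k)}=b^{O(1)},\qquad b^{C}=\OO(k^{\eps})\quad\text{for all constants } C,\eps>0 .
\end{equation}
The second bound follows from the AM--GM inequality.

``Whp'' means with probability $1-n^{-\gamma}$ for an arbitrarily large constant $\gamma$,
and $c$ stands for sufficiently large constants.
Each randomized subroutine has its own seed and is applied only to substrings of the input.
Hence, by a union bound, its whp guarantees hold in all its applications.
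Failures of such guarantees, including collisions of Karp--Rabin fingerprints, are negligible in all our estimates.
A computation that exceeds its time or space bound is aborted.

Hash functions are $O(\log n)$-wise independent and map into large polynomial ranges.
If events with this degree of independence have total probability $\mu$, then whp $O(\mu+\log n)$ of them occur,
and whp at least one occurs if $\mu\ge c\log n$~\cite{SSS95}.

\subsection{Grammars}

Let $\lz(z)$ be the number of phrases in the LZ77 parse of $z$.
The next lemma collects standard properties of locally consistent parsing by recompression~\cite{MSU97,Jez15}.
We include the proof.

\begin{lemma}\label{l-grammar}
There is a random map that assigns to each string $z$ a grammar $G(z)$ generating $z$.
It is a nonempty set of rules of $O(\log n)$ bits each, and whp:
\begin{enumerate}
\item $|G(z)|=\OO(1+\lz(z))$ and $|G(x)\triangle G(y)|=\OO(\ED(x,y))$.
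\item A string $z$ can be stored in space $\OO(1+\lz(z))$ so that appending a symbol, reading a symbol and
computing the Karp--Rabin fingerprint of a substring take time $\OO(1)$.
This representation and $G(z)$ can be obtained from each other in time $\OO(|G(z)|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We perform $c\log n$ rounds.
A round divides the current sequence into groups and replaces each group by a name, which is a hash of the round number and the group.
In odd rounds the groups are the maximal runs of equal symbols.
In even rounds a hash labels each symbol \emph{left} or \emph{right}.
Adjacent left--right pairs form groups, and the other symbols are singletons.
After an odd round adjacent symbols differ, so each adjacent pair is then merged with probability $1/4$.
Hence whp one symbol remains at the end.
$G(z)$ consists of a start rule and the rules defining the names, with runs stored as a symbol and an exponent.

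Consider two occurrences of the same substring, in one string or in two.
We claim that after $h$ rounds they contain a common \emph{core}, a sequence of equal symbols covering the same part of the substring,
and that at most $2h$ other symbols intersect each occurrence.
Indeed, whether two adjacent symbols are separated depends on those two symbols only.
So all of the core, except for at most one group at each end, is grouped in the same way in both occurrences.

Applied to the stretches of an optimal alignment, the claim bounds $|G(x)\triangle G(y)|$.
Applied to an LZ77 phrase and its source, it shows that only $\OO(1)$ symbols intersecting the phrase can be leftmost occurrences of their names.
This bounds $|G(z)|$.

For item 2, each round keeps one open group and passes finished groups to the next round.
The string is the concatenation of the open groups.
Each finished name occurs in $G(z)$, and we store its rule, length and fingerprint.
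Queries descend through $O(\log n)$ rounds, and closing the open groups yields $G(z)$.
\end{proof}

By binary search on fingerprints, longest common extension queries between stored strings take time $\OO(1)$.
So we can use the algorithm of Landau and Vishkin, which keeps one furthest-reaching point per diagonal.
Let $\best(p,z)$ be the least edit distance between $p$ and a suffix of $z$, or $\infty$ if it exceeds $k$.

\begin{proposition}[\cite{LV89}]\label{p-lv}
For stored strings, $d=\min(\ED(x,y),t)$ can be computed in time $\OO(1+d^2)$ and extra space $\OO(t)$.
The values $\best(p,z[1,j])$ for $k$ consecutive indices $j$ can be computed in time $\OO(k^2)$ and extra space $\OO(k)$.
\end{proposition}

The following de-amortization is in the manner of~\cite{CJPS12}.

\begin{lemma}\label{l-online}
If $p$ is stored and a stored string $z$ grows from the empty string, then $\best(p,z)$ can be reported
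after each symbol in time $\OO(k)$ and extra space $\OO(k)$.
\end{lemma}

\begin{proof}
If $|p|\le4k$, we update one column of the usual dynamic program per symbol.
Otherwise let $p=p'p''$ with $|p''|=4k$, and call the positions in $((a-1)k,ak]$ \emph{batch $a$}.
We compute $\best(p',z[1,j])$ for all $j$ in a batch while the next batch arrives, using Proposition~\ref{p-lv}.
The value for $j=0$ is trivial.

Up to the threshold $k$, $\best(p,z[1,\ell])$ is the minimum of $\best(p',z[1,j])+\ED(p'',z(j,\ell])$ over $\ell-5k\le j\le\ell-3k$.
For $\ell$ in batch $a$ these $j$ lie in $((a-6)k,(a-3)k]$, so their values are known when batch $a-1$ starts.
Use them as the top row of the dynamic program for $p''$, with $\infty$ elsewhere.
During batch $a-1$ we advance this program from column $(a-6)k$ to column $(a-1)k$, at five columns per symbol.
During batch $a$ we advance it by one column per symbol and read off the answers.
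\end{proof}

\subsection{Hashing tools}

The first tool is a form of precision sampling~\cite{AKO10}.
For a power of two $\tau$, a \emph{random $\tau$-scale} is a power of two $\sigma\ge1$ with
$\Pr[\sigma\le 2^a]=\min(1,c\,2^a\log n/\tau)$ for all $a\ge0$. In particular $\sigma\le\tau$.
We draw a sequence $\sigma_1,\sigma_2,\dots$ of such scales by hashing the index.

\begin{lemma}\label{l-scale}
We have $\E[1/\sigma_j]=O(\log^2 n/\tau)$.
If $d_1,d_2,\dots\ge0$ are fixed integers with sum at least $\tau$, then whp $\sigma_j\le d_j$ for some $j$.
\end{lemma}

\begin{proof}
Each of the $O(\log n)$ possible values of $\sigma_j$ contributes $O(\log n/\tau)$ to the expectation.
Also $\Pr[\sigma_j\le d_j]\ge\min(1,c\,d_j\log n/2\tau)$.
So one of these events is certain, or their total probability is at least $(c/2)\log n$.
\end{proof}

The \emph{min-hash} of a multiset is defined as follows.
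Replace the copies of each value $v$ by the pairs $(v,1),(v,2),\dots$, take the pair with the least hash, and return its value $v$.
Suppose that two multisets of size $\rho$ become equal after $u$ elements are removed from each.
Then their sets of pairs differ in at most $2u$ elements.
Our hash functions are approximately min-wise independent~\cite{Ind01}, so the two min-hashes differ with probability $O(u/\rho)$.
A min-hash is maintained over a sliding window in time $\OO(1)$ per step, using counters and a heap.

The last tool is standard sparse recovery (see e.g.~\cite{GM11}). We fix a prime field $\F$ of large polynomial size.

\begin{proposition}\label{p-sparse}
For every $K$ there is a random linear map $A$ from vectors over $\F$ of dimension $n^{O(1)}$ to $\F^{O(K\log n)}$
whose columns have $O(\log n)$ nonzero entries, computable in time $\OO(1)$.
Given the $h$ nonzero entries of $Av$, a decoder runs in time $\OO(1+h)$ and returns a vector with at most $h$ nonzero entries or fails.
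For fixed $v$, whp it returns $v$ or fails, and whp it does not fail if $v$ has at most $K$ nonzero entries.
\end{proposition}

\begin{proof}
Hash the coordinates into $2K$ buckets, $c\log n$ times independently.
Each bucket stores $\sum v_a$, $\sum av_a$ and $\sum v_a\zeta^a$ for a random $\zeta\in\F$.
Whp this identifies and decodes exactly the buckets with one nonzero coordinate.
If $v$ is $K$-sparse, whp each nonzero coordinate is alone in some bucket.
A global sum $\sum v_a\zeta^a$ tests whether all of $v$ was found.
\end{proof}

\section{Decomposition algorithm}

We need a decomposition with guarantees like those of~\cite{BK23a}.
Given a parameter $D$, we \emph{mark} each string of length $2^j$, for $j\ge0$, with probability $1/(2^jD)$, by hashing its fingerprint.
We read the input from left to right, and cut as soon as the current block has a marked suffix.
The next block then starts as the empty string, so the last block may be empty.
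This is the \emph{$D$-decomposition} of the input.

\begin{lemma}\label{l-decomp}
\leavevmode
\begin{enumerate}
\item Whp each block $z$ has $\lz(z)=\OO(D)$.
The decomposition is computed online in time $\OO(1)$ per symbol and space $\OO(D)$, with the current block stored as in Lemma~\ref{l-grammar}.
\item Let $d=\ED(x,y)$ and let $u$ be any string. With probability $1-O((d+1)\log n/D)$,
the decompositions of $x$ and $y$ are compatible, and the cuts of $uy$ that come after a symbol of $y$ are exactly the cuts of $y$.
\item The probability of a cut right after one of $\ell$ given positions is at most $2\ell/D$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Whp every substring of the input with $c\,2^jD\log n$ distinct substrings of length $2^j$ contains a marked one.
A block without its last symbol contains no marked substring.
Rounding $\ell$ up to a power of two, we see that it has $O(\ell D\log n)$ distinct substrings of length $\ell$, for every $\ell$.
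A string with at most $\delta\ell$ distinct substrings of each length $\ell$ has $O(\delta\log n)$ LZ77 phrases~\cite{RRRS13}.
Testing for a marked suffix takes $O(\log n)$ fingerprint queries.

2. Fix an optimal alignment.
Call a substring of $x$ or $y$ \emph{dirty} if it does not lie within one stretch.
Also call dirty the substrings of $uy$ that meet both $u$ and $y$.
At most $(2d+1)2^j$ substrings of length $2^j$ are dirty, so with the stated probability none of them is marked.
In that case the alignment pairs the marked substrings of $x$ with those of $y$, preserving order.
Each cut is made at the earliest end of a marked substring that starts after the previous cut.
By induction the cuts of $x$ and $y$ come after symbols matched to each other, which gives compatibility.
After the last cut within $u$, the earliest-ending marked substring of $uy$ cannot lie in $u$ or cross into $y$ from $u$.
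It therefore lies in $y$, and the remaining cuts are those of $y$.

3. A marked substring ends at a given position with probability at most $\sum_j 1/(2^jD)\le 2/D$.
\end{proof}

\section{Fingerprinting a block}

\begin{theorem}\label{t-finger}
For every power of two $t\le 2k$ there is a random map $F_t$ from strings to $O(\log n)$ bits such that for all $x,y$:
\begin{enumerate}
\item If $\ED(x,y)\ge t$, then whp $F_t(x)\ne F_t(y)$.
\item $\Pr[F_t(x)\ne F_t(y)]\le b^{O(1)}\cdot\ED(x,y)/t$.
\end{enumerate}
$F_t(x)$ is computed in one pass in space $\OO(bt)$.
Starting, reading a symbol and finishing each take time $\OO(b^2t)$.
\end{theorem}

The recursion of~\cite{OR07} loses a polylogarithmic factor on each level of a tree with arity about $b$.
By~\eqref{e-b} we can afford $O(1+\log_b k)$ levels, which cover only strings of length polynomial in $k$.
To handle longer strings, we first split them into pieces that are periodic except at $k^{O(1)}$ places.
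We then build a shallow tree over those places.

\subsection{Splitting into almost periodic pieces}

A \emph{window} is a substring of length $2t$ at a given position.
It is \emph{aperiodic} if it has no period at most $t$. Let $Q=c\,t^2\log n$.

\begin{lemma}\label{l-pieces}
A string can be randomly split into pieces that whp have at most $Q$ aperiodic windows each.
The splittings of $x$ and $y$ are compatible with probability $1-O(\ED(x,y)\log^2n/t)$.
They are computed online in space $\OO(t)$ and time $\OO(t)$ per symbol.
\end{lemma}

\begin{proof}
We make independent passes $j=\lceil\log n\rceil,\dots,0$, and each pass cuts every current piece at most once.
Pass $j$ draws a hash function and a uniform offset $o\in[0,t)$.
A window of a piece is \emph{eligible} if it is aperiodic and ends at a position $p>2^j$ of the piece.
Its \emph{label} is its content together with $\lfloor(p+o)/t\rfloor$.
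By hashing the label we \emph{select} it with probability $1/t^2$.
The piece is cut after its first selected window, if there is one.

Equal windows at distance less than $t$ have a period less than $t$, so the eligible windows of a piece have distinct labels.
Call the first $Q$ of them \emph{candidates}.
Whp, if a piece has at least $Q$ eligible windows, then a candidate is selected.

We claim that after pass $j$ each piece has at most $Q$ aperiodic windows ending beyond its position $2^j$.
This is clear for an uncut piece and for the left part of a cut piece.
In the right part, such windows ended beyond position $2^{j+1}$ before the cut, and induction applies.
For $j=0$ this is the first statement.

Now consider corresponding pieces at distance $d\ge1$ before pass $j$, with an optimal alignment.
A candidate in either piece is \emph{regular} if it lies in a stretch and its partner in the other piece is eligible and has the same label.
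At most $O(td)$ candidates do not lie in a stretch.
Partners differ in position by at most $d$.
So $O(d)$ candidates have an ineligible partner, and in expectation over $o$, $O(Qd/t)$ have a partner with another label.
An irregular candidate is therefore selected with probability $O((td+Qd/t)/t^2)=O(d\log n/t)$.
If none is selected, the partner of the first selected window of either piece is selected too.
Since the alignment preserves order, the two cuts come after partners, or neither piece is cut.
Summing over pieces and passes gives the second statement.

Online, all passes run together, and a cut made by pass $j$ restarts the later passes.
They need only the last $2t$ symbols, whose period is found in time $O(t)$.
\end{proof}

\subsection{The tree of a piece}

Let $x$ have at most $Q$ aperiodic windows.
Let $Z=6t^2$, and let $w$ be the least power of $b$ with $w\ge c\,tQZ$.
Place $x$ on the integer line, starting at a uniformly random position in $[0,w)$, and fill all other positions with a new \emph{blank} symbol.
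This adds at most $4t$ aperiodic windows.
The \emph{cells} are the intervals $[jw,(j+1)w)$ for $0\le j\le\lceil n/w\rceil+1$.
The \emph{zone} of a multiple $g$ of $w$ is $[g-Z,g+Z)$.
We call $x$ \emph{clean} if it has a period at most $t$ on each zone.
An unclean string has an aperiodic window inside a zone, so $x$ is clean with probability at least $1-1/t$.
The following definitions are for clean strings.

\medskip\noindent\emph{Weights.}
Let $U_g$ be the two-way infinite periodic sequence that agrees with $x$ on the zone of $g$.
The \emph{weight} of a cell $[g,g')$ is
\[
\omega=\min\Big(\{t\}\cup\big\{\ED(x[g,g'),\,U_g[g,g'+\eta))\;:\;|\eta|\le t,\ U_g[p+\eta]=U_{g'}[p]\text{ for all }p\big\}\Big).
\]
Equivalently, $\omega$ is the least number of edits that make the sequence
\begin{equation}\label{e-hat}
U_g(-\infty,g)\cdot x[g,g')\cdot U_{g'}[g',\infty)
\end{equation}
periodic, capped at $t$.
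Indeed, a periodic outcome must be a translate of $U_g$, and common prefixes and suffixes can be stripped without changing the distance.
So if $\omega<t$, the cell can be \emph{repaired} by $\omega$ edits inside it, after which the cell and its two zones are periodic.

A cell has weight $0$ unless it or one of its zones meets an aperiodic window.
Hence the total weight is at most $c\,tQ$. Let $H$ be the least integer with $b^{H-1}\ge c\,tQ$.

\medskip\noindent\emph{Nodes.}
Each cell is the root of a complete $b$-ary tree of intervals whose leaves are single positions.
Above the cells we proceed as in a skip list.
Hash the number $j$ of each cell to a uniform $\xi_j\in(0,1]$.
For $0\le i<H$, cell $j$ is an \emph{$i$-leader} if its weight satisfies $\omega_j\ge\xi_jb^i$.
In addition the first cell is an $i$-leader for all $i\le H$, and it is the only $H$-leader.
An \emph{$i$-group} consists of an $i$-leader and the following cells up to, but excluding, the next $i$-leader.
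The children of a $0$-group are its cells.
For $i\ge1$, the children of an $i$-group are the $(i-1)$-groups within it.
The $H$-group is the root.
Since $w$ and $b^H$ are at most $b^2k^{O(1)}$, the tree has height $O(1+\log_bk)$.

Let $\Omega_0=0$, and let $\Omega_i=c\,b^i\log n$ for $i\ge1$.

\begin{lemma}\label{l-shape}
Whp, for all $i$, the cells of an $i$-group other than its leader have total weight at most $\Omega_i$,
and for $i\ge1$ an $i$-group has $O(b\log n)$ children.
\end{lemma}

\begin{proof}
Every cell of positive weight is a $0$-leader.
Let $1\le i<H$. Cell $j$ is an $i$-leader with probability $\min(1,\omega_j/b^i)$.
So whp each run of cells of total weight above $\Omega_i$ contains an $i$-leader.

Let $\pi_j=\min(1,\omega_j/b^{i-1})$.
Cell $j$ is an $i$-leader with probability at least $\pi_j/b$.
So whp every run without an $i$-leader has $\sum\pi_j\le c\,b\log n$.
Whp every run with such a sum contains $O(b\log n)$ $(i-1)$-leaders.
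For $i=H$ the total weight is at most $b^{H-1}$, so $\sum_j\pi_j\le1$ and both claims follow.
\end{proof}

\subsection{Fingerprints of nodes}

For a node $I$, a power of two $\tau$ and a shift $s\ge0$ with $s+\tau\le t$,
we define a fingerprint $f_x(I,s,\tau)$ of $x[I+s]$ by the first applicable rule below.
Each height of the tree has its own independent randomness, shared by all nodes and shifts.
\begin{itemize}
\item[(a)] If $\tau>|I|$, the fingerprint is $0$.
\item[(b)] If $I$ is a leaf, it is the symbol $x[I+s]$.
\item[(c)] If $I$ is an $i$-group and $\tau\ge8\Omega_i$, it is $f_x(C,s,\lceil\tau/8\rceil)$, where $C$ is the leader of $I$.
This rule covers all $0$-groups, and never the root.
\item[(d)] Otherwise, let $J_1,J_2,\dots$ be the children of $I$, and let $\sigma_1,\sigma_2,\dots$ be random $\tau$-scales.
Put $\rho_j=\lceil\sigma_j/8\rceil$ and $\tau_j=\lceil\sigma_j/2\rceil$.
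Let $v_j$ be the min-hash of the multiset $\{f_x(J_j,s+a,\tau_j):0\le a<\rho_j\}$.
The fingerprint is the Karp--Rabin fingerprint of the sequence of pairs $(|J_j|,v_j)$.
\end{itemize}
Since $\rho_j-1+\tau_j\le\sigma_j\le\tau$, the recursive calls are defined, and $f_x(I,s,\tau)$ reads fewer than $\tau$ symbols beyond $I+s$.
If $x$ is clean, let $f_\tau(x)=f_x(\mathrm{root},0,\tau)$.
Otherwise let $f_\tau(x)$ be the Karp--Rabin fingerprint of $x$ with a distinguishing flag.

In the next two lemmas $x$ and $y$ have at most $Q$ aperiodic windows, and they are processed with the same randomness.
A \emph{common node} is an interval that is a node of the same height in both trees.

\begin{lemma}\label{l-sound}
Whp, $f_\tau(x)=f_\tau(y)$ implies $\ED(x,y)<\tau$.
\end{lemma}

\begin{proof}
We may assume that both strings are clean. We prove by induction that for all common nodes $I$,
\[
f_x(I,s,\tau)=f_y(I,s',\tau)\quad\Longrightarrow\quad\ED(x[I+s],y[I+s'])<\tau .
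\]
This suffices, because erasing the blanks does not increase the edit distance. Rules (a) and (b) are immediate.

Under rule (d), the two nodes have the same children and the same values $v_j$.
So for each $j$ there are $a,a'<\rho_j$ with $f_x(J_j,s+a,\tau_j)=f_y(J_j,s'+a',\tau_j)$.
Shifting an interval by one position costs at most two edits. By induction,
\[
d_j:=\ED(x[J_j+s],y[J_j+s'])<\tau_j+4(\rho_j-1)\le\sigma_j .
\]
The numbers $d_j$ do not depend on the scales, and there are polynomially many choices of $I,s,s',\tau$.
So Lemma~\ref{l-scale} shows that whp $\sum_jd_j<\tau$ in all these cases.

Under rule (c), let $\tau'=\lceil\tau/8\rceil$ and write $I=C\cup R$ with $R=[g,\beta)$.
By induction, $x[C+s]$ and $y[C+s']$ have an alignment with fewer than $\tau'\le t$ edits.
Among the last $Z/2$ symbols of $x[C+s]$ it has a stretch of length at least $2t$.
That stretch and its partner lie in the zone of $g$.
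Let $U$ and $U'$ be the periodic extensions of this zone in $x$ and in $y$.
It follows that $U[p+s]=U'[p+s'+\delta]$ for all $p$, for some $|\delta|<\tau'$.
Hence $\ED(U[R+s],U'[R+s'])\le2(\tau'-1)$.

By Lemma~\ref{l-shape}, the cells of $R$ have total weight at most $\Omega_i<t$, so we can repair them all.
Consecutive cells share a zone, so this turns $x[g,\beta+s)$ into $U[g,\beta+s+\eta)$ with $|\eta|\le\Omega_i$.
Thus $\ED(x[g,\beta+s),U[g,\beta+s))\le2\Omega_i$.
Stripping the common prefix of length $s$ gives $\ED(x[R+s],U[R+s])\le2\Omega_i$.
The same holds for $y$ and $U'$. Altogether,
\[
\ED(x[I+s],y[I+s'])\le3(\tau'-1)+4\Omega_i\le 3\tau/8+\tau/2<\tau.\qedhere
\]
\end{proof}

\begin{lemma}\label{l-complete}
$\Pr[f_\tau(x)\ne f_\tau(y)]\le b^{O(1)}\cdot\ED(x,y)/\tau$.
\end{lemma}

\begin{proof}
We may assume $1\le d=\ED(x,y)<t$.
Fix an optimal alignment and extend it by matching the blanks.
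Locate each deletion and substitution at the affected position of $x$, and each insertion at the next position of $x$.
With probability at least $1-3/t$, both strings are clean and no edit lies in a zone. Fix such a placement.

If cell $j$ contains $d_j$ edits, then its sequences~\eqref{e-hat} for $x$ and for $y$ differ, up to translation, by these $d_j$ edits.
So its two weights differ by at most $d_j$.
It is therefore an $(i-1)$-leader in exactly one of the strings with probability at most $d_j/b^{i-1}$.
Whenever this happens for some $1\le i\le H$, put $8\Omega_i$ \emph{tokens} at the middle of the cell.
The expected number of tokens is $\OO(bd)$.
Now fix the numbers $\xi_j$ so that Lemma~\ref{l-shape} holds for both strings.
Let $e(X)$ be the number of edits and tokens in a set $X$ of positions.

Let $\lambda_0=1$ and $\lambda_h=c\log^2n\cdot(\lambda_{h-1}+b\log n)$.
We claim the following for each common node $I=[\alpha,\beta)$ of height $h$.
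If the alignment matches $x[\alpha+s]$ with $y[\alpha+s']$, then
\begin{equation}\label{e-claim}
\Pr[f_x(I,s,\tau)\ne f_y(I,s',\tau)]\le\lambda_h\,e(X)/\tau,\qquad\text{where }X=[\alpha+s,\beta+s+\tau).
\end{equation}
Under rules (a) and (b) the fingerprints are equal.
Under rule (c) the claim follows by induction, as $\lambda_h\ge8\lambda_{h-1}$.

Consider rule (d).
If $I$ has different children in the two trees, then it is an $i$-group containing a cell that is an $(i-1)$-leader in only one string.
Then $e(X)\ge8\Omega_i>\tau$ and~\eqref{e-claim} is trivial.

Otherwise consider a child $J_j=[\alpha',\beta')$ and fix $\sigma_j$.
If $\tau_j>|J_j|$, both values $v_j$ are $0$.
If not, then $\sigma_j\le\min(t,2|J_j|)$, and we use the set
\[
X_j=X\cap\big[\alpha'+s,\ \beta'+s+\min(t,2|J_j|)\big).
\]
Among the positions $\alpha'+s+a$ with $0\le a<\rho_j$, at most $e(X)$ are unmatched.
Each of the others is matched with a position $\alpha'+s'+a'$ of $y$ such that $|a'-a|\le e(X)$.
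This gives at least $\rho_j-3e(X)$ disjoint pairs $(a,a')$ with $0\le a,a'<\rho_j$.
By induction, the two fingerprints in such a pair differ with probability at most $\lambda_{h-1}e(X_j)/\tau_j$.
Hence the two min-hashes $v_j$ differ with probability
\[
O\big(e(X)/\rho_j+\lambda_{h-1}e(X_j)/\tau_j\big)=O\big((e(X)+\lambda_{h-1}e(X_j))/\sigma_j\big).
\]
We average over $\sigma_j$ by Lemma~\ref{l-scale} and sum over the $O(b\log n)$ children.
The children have equal lengths or lengths at least $w>t$, so each position lies in at most three of the sets $X_j$.
This proves~\eqref{e-claim}.

Apply~\eqref{e-claim} to the root with $s=s'=0$; position $0$ is a blank matched with itself.
By~\eqref{e-b} we have $\lambda_h=b^{O(1)}$ at the root, and $\E[e(X)]=\OO(bd)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-finger}]
Split $x$ into pieces $x_1,x_2,\dots$ by Lemma~\ref{l-pieces}, and draw random $t$-scales $\sigma_1,\sigma_2,\dots$.
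Let $F_t(x)$ be the Karp--Rabin fingerprint of the sequence $f_{\sigma_1}(x_1),f_{\sigma_2}(x_2),\dots$.

If $F_t(x)=F_t(y)$, then the strings have equally many pieces, and $\ED(x_j,y_j)<\sigma_j$ for all $j$ by Lemma~\ref{l-sound}.
Lemma~\ref{l-scale} then gives $\ED(x,y)<t$. This proves item 1.
For compatible splittings, Lemma~\ref{l-complete} bounds the probability that $F_t(x)\ne F_t(y)$ by
$\sum_jb^{O(1)}\ED(x_j,y_j)\,\E[1/\sigma_j]$.
With Lemmas~\ref{l-scale} and~\ref{l-pieces} this proves item 2.

It remains to evaluate $f$ on a piece in one pass.
The \emph{table} of a node lists its fingerprints for all $s$ and $\tau$, and has size $\OO(t)$.
For a node $[\alpha,\beta)$ inside a cell, the fingerprint depends only on the height, on $\tau$ and on the position $\alpha+s$.
Consider the height at which nodes have length in $[t,bt)$.
Once such a node and the next $t$ symbols have arrived, we compute the fingerprints at all these $O(bt)$ positions,
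for all scales and all heights up to this one.
This sharing among shifts is as in~\cite{AO12}.
With sliding min-hashes it takes time $\OO(b^2t)$ and space $\OO(bt)$.

At each greater height we keep the table of one unfinished node.
When a child is finished, we slide a min-hash over its table and extend the fingerprints of the parent, in time $\OO(t)$.
A group copies its entries for rule (c) from its leader.
At most one node per height is finished at a time.

Cleanness is checked window by window.
The weight of a cell is computed by a dynamic program in a band of width $O(t)$ against $U_g$, of which we store one period.
When the cell ends, string matching on $O(t)$ symbols finds the admissible values of $\eta$.
The weight tells us which groups end before this cell.

Finally, we never read the padding.
Inside a cell, a node that sees only blanks has a table that depends only on its height and is constant in $s$.
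At either end of the piece we pass $O(b)$ such tables to a parent at each height.
A cell with a blank zone has weight $t$ if its other zone is not blank, and otherwise its weight is its number of non-blank symbols, capped at $t$.
The blank cells at the end have weight $0$ and belong to the last $0$-group, so they need no work.
\end{proof}

\section{Encoding a string}

\begin{theorem}\label{t-enc}
There are $\Lambda=b^{O(1)}$, $M=kb^{O(1)}$, a random map $\Enc$ from strings to $\F^M$ and a decoder $\Dec$ such that for all $x,y$:
\begin{enumerate}
\item $\E[\Ham(\Enc(x),\Enc(y))]\le\Lambda\cdot\ED(x,y)$.
\item Whp $\Dec(\Enc(x)-\Enc(y))$ equals $\ED(x,y)$ if this is at most $k$, and $\infty$ otherwise.
\item Given the $h$ nonzero entries of its input, $\Dec$ takes time $\OO(k(1+h))$ and space $\OO(k+h)$.
\item $\Enc$ is computed in one pass in space $kb^{O(1)}$.
Any $W$ consecutive steps take total time $\OO(Wk)+kb^{O(1)}$, where a step reads a symbol, or finishes a string and starts another.
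\end{enumerate}
\end{theorem}

\begin{proof}
Let $t_L$ be the least power of two above $k$, and let $t_{i-1}=\max(1,t_i/b^2)$.
Take the least $L$ for which $t_0=1$, so that $L=O(1+\log_bk)$.
We construct $\Enc_i$ and $\Dec_i$ that satisfy item 1 with a factor $\Lambda_i$,
and that whp return $\ED(x,y)$ if it is less than $t_i$ and $\infty$ otherwise.
Then $\Enc=\Enc_L$, and $\Dec$ is $\Dec_L$ with values above $k$ replaced by $\infty$.
For $i=0$ we use a Karp--Rabin fingerprint, with $\Lambda_0=1$.

\medskip\noindent\emph{The encoder.}
$\Enc_i(x)$ is the concatenation of $R=c\log n$ independent \emph{copies} of the following.
Compute the $D$-decomposition $x_1,\dots,x_u$ of $x$ for $D=c\,t_i\log n$.
Draw a grammar map $G$, a fingerprint $F=F_{t_{i-1}}$ and an encoder $\Enc_{i-1}$, all shared by the blocks.
Form a sparse vector $\Phi(x)$ with one coordinate holding $u$ and, for each block $x_j$:
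\begin{itemize}
\item a $1$ in coordinate $(\mathrm{rule},j,F(x_j),r)$ for each rule $r\in G(x_j)$;
\item a $1$ in coordinate $(\mathrm{pad},j,F(x_j),a)$ for $1\le a\le\min(|x_j|,t_i)$;
\item the $a$-th entry of $\Enc_{i-1}(x_j)$ in coordinate $(\mathrm{sub},j,a)$, for each $a$.
\end{itemize}
We call the first two kinds of coordinates \emph{watermarked}.
A block has $\OO(t_i)$ of them, by Lemmas~\ref{l-grammar} and~\ref{l-decomp}.
The copy outputs $A\Phi(x)$, where $A$ is the map of Proposition~\ref{p-sparse} with a capacity $K_i$ chosen next.

\medskip\noindent\emph{Hamming distance.}
Let $d=\ED(x,y)\ge1$.
By Lemma~\ref{l-decomp}, the decompositions in a copy are incompatible with probability at most $d/4t_i$.
Suppose that they are compatible, and let $d_j=\ED(x_j,y_j)$.
If $F(x_j)=F(y_j)$, then $\OO(d_j)$ watermarked coordinates of block $j$ differ.
Otherwise $\OO(t_i)$ of them differ, but this has probability at most $b^{O(1)}d_j/t_{i-1}$, and $t_i\le b^2t_{i-1}$.
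So in expectation $\Phi(x)-\Phi(y)$ has at most $\mu_id$ nonzero entries,
where $\mu_i=\Lambda_{i-1}+b^{C}$ for an absolute constant $C$.

Set $K_i=4\mu_it_i$. Even for incompatible decompositions, at most all $O(K_i\log n)$ outputs of the copy differ.
So the expected number of differing outputs of a copy is
\[
O(\log n)\cdot\mu_id+\frac{d}{4t_i}\cdot O(K_i\log n)=O(\mu_id\log n).
\]
Thus we can take $\Lambda_i=O(\log^2n)(\Lambda_{i-1}+b^C)$, which is $b^{O(1)}$ by~\eqref{e-b}.
The length of $\Enc_i$ is $O(RK_i\log n)=t_ib^{O(1)}$. This proves item 1.

\medskip\noindent\emph{The decoder.}
In each copy we try to recover $\Phi(x)-\Phi(y)$.
If recovery fails or the numbers of blocks differ, the copy returns $\infty$.
Otherwise we treat each block $j$ as follows.

If $F(x_j)\ne F(y_j)$, none of its watermarked coordinates cancel.
We recognize this case by seeing two different watermarks.
The rules with value $1$ form $G(x_j)$, and those with value $-1$ form $G(y_j)$.
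We compute $\min(\ED(x_j,y_j),t_i)$ from these grammars by Proposition~\ref{p-lv}.

If $F(x_j)=F(y_j)$, then whp $\ED(x_j,y_j)<t_{i-1}$, and $\Dec_{i-1}$ finds this distance from the coordinates $(\mathrm{sub},j,\cdot)$.
A zero vector always decodes to $0$, so we skip such calls.

The copy returns the sum of the values found if it is less than $t_i$, and $\infty$ otherwise.
$\Dec_i$ returns the minimum over the copies.
Whp each finite value returned by a copy equals $\sum_j\ED(x_j,y_j)\ge d$.
If $d<t_i$, then by Markov's inequality each copy has, with probability at least $1/2$,
compatible decompositions and at most $K_i$ nonzero entries in $\Phi(x)-\Phi(y)$.
Such a copy returns $d$, and whp there is one.
There are $O(R^L)=b^{O(1)}$ encoders in the recursion, each applied to substrings of $x$ and $y$, so a union bound proves item 2.

Recovery does not increase the number of nonzero entries, so the calls at each level have at most $h$ entries in total.
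A pair of blocks with different watermarks accounts for some number $h'$ of entries.
Because of the pad coordinates, $h'\ge\min(\max(|x_j|,|y_j|),t_i)\ge\min(\ED(x_j,y_j),t_i)$.
So this pair takes time $\OO(h't_i)$. This proves item 3.

\medskip\noindent\emph{One pass.}
A copy keeps the current block, the states of $F$ and $\Enc_{i-1}$ on that block, and the nonzero entries of its output so far.
When the block ends, it adds the contribution of the block to the output, in time $\OO(1)$ per nonzero coordinate.
At level $i$ there are $R^{L-i+1}=b^{O(1)}$ copies running in parallel, so the space is $kb^{O(1)}$.

In a step, each copy finishes $O(L)$ blocks.
By Theorem~\ref{t-finger}, the decompositions and fingerprints take time
\[
\sum_{i=1}^LR^{L-i+1}\cdot\OO(b^2t_{i-1})\le\sum_{i=1}^L\OO\big(k(R/b^2)^{L-i}+R^Lb^2\big)=\OO(k)
\]
per step, where we used~\eqref{e-b}.
By induction on $i$, a block of length $\ell$ contributes at most $(\ell+1)(\log n)^{O(i)}\le(\ell+1)b^{O(1)}$ nonzero coordinates.
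It also contributes at most $kb^{O(1)}$.
So the blocks that begin and end within the given $W$ steps take time $Wb^{O(1)}=\OO(Wk)$.
The $b^{O(1)}$ blocks begun earlier take time $kb^{O(1)}$. This proves item 4.
\end{proof}

\subsection{$k$-mismatch approximate pattern matching}

The encodings are compared by the following algorithm, which we call the \emph{CKP algorithm}.

\begin{proposition}[\cite{CKP19}]\label{p-ckp}
For streams of length $n^{O(1)}$ over an alphabet of size $n^{O(1)}$, there is a randomized algorithm
that reads a pattern and then a text in space $\OO(K)$ and time $\OO(\sqrt K)$ per symbol.
After each text symbol it reports whether the current suffix is within Hamming distance $K$ of the pattern.
If so, it lists on request, in time $\OO(K)$, the mismatching positions together with both symbols at each.
It is correct whp.
\end{proposition}

\section{Algorithm overview}

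We decompose the pattern and the text with a parameter somewhat larger than $M$.
With good probability the blocks of an occurrence correspond to the blocks of the pattern.
The cost of the occurrence then has three parts.

The inner blocks are encoded by $\Enc$ and compared by the CKP algorithm.
For the first block the starting point is free.
We therefore compare every text block with the first pattern block while it arrives, and append the result to its encoding.
A forced mismatch makes the CKP algorithm return that result when we need it.
The last block is compared with the current text block directly.

The last block of the pattern is long with good probability, so the rest of the work may lag behind the input.
This lets us spread it evenly.
To limit the number of encodings, we merge consecutive short blocks.

\section{Description of the algorithm}

We execute $c\log n$ independent \emph{runs} and output the least of their answers.
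Let $K=10(\Lambda+1)k+1$, $W=K+M$ and $D=c\,W\log n$.
A run draws a $D$-decomposition, an encoder $\Enc$ and a uniform integer $\theta\in[W,2W)$.
It decomposes the pattern and the text separately, using the same marks.
Let $P_1,\dots,P_u$ be the blocks of the pattern.
If $u\ge2$ and $\min(|P_1|,|P_u|)<5W$, the run is \emph{abandoned} and always answers $\infty$.

A block is \emph{long} if its length is at least $\theta$, and \emph{short} otherwise.
A \emph{segment} is a long block or a maximal sequence of consecutive short blocks.
Let $S_1=P_1,S_2,\dots,S_v=P_u$ be the segments of the pattern.

\medskip\noindent\emph{Symbol arrival.}
We append the symbol to the current block $z$ and test for a cut.
We keep $P_1$ and $P_u$ stored once they are complete.
On each block after $P_1$, in the pattern and in the text, we maintain $\best(P_1,z)$ by Lemma~\ref{l-online}.
On each text block we also maintain $\ED(P_u,z)$, up to the threshold $k$, by the dynamic program restricted to $2k+1$ diagonals.
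The symbol is put in a buffer. If a cut follows it, we also record the cut and the final value of $\best(P_1,z)$.

\medskip\noindent\emph{Committing a segment.}
A background process reads the buffer.
We divide the input, the pattern followed by the text, into \emph{epochs} of $W$ symbols, and process epoch $j$ during epoch $j+3$.
The process thus sees $2W$ symbols ahead, and it can tell at each cut whether a segment ends there.
It streams each segment through $\Enc$.
When a segment $S$ with last block $B$ ends at a cut, it forms the string of $M+1$ symbols
\[
\code(S)=\Enc(S)\cdot\best(P_1,B).
\]
The CKP algorithm, with threshold $K$, receives the pattern
\[
\bot\cdot\code(S_2)\cdots\code(S_{v-1}),
\]
where $\bot$ is a new symbol. Its text is the concatenation of the codes of the text segments.

After sending the code of a text segment, we compute a value $V$ for the cut that ends this segment.
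If the CKP algorithm reports no occurrence, then $V=\infty$.
Otherwise let $S'_1,\dots,S'_{v-1}$ be the last $v-1$ text segments, and let $B'$ be the last block of $S'_1$.
The mismatch at $\bot$ reveals $\best(P_1,B')$.
The other mismatches give the nonzero entries of $\Enc(S_j)-\Enc(S'_j)$ for $2\le j<v$. We set
\[
V=\best(P_1,B')+\sum_{j=2}^{v-1}\Dec\big(\Enc(S_j)-\Enc(S'_j)\big).
\]
We retain $V$ as long as its cut is the most recent one.

\medskip\noindent\emph{Pattern edit distance query.}
Let $z$ be the current text block.
If $u=1$, the run answers $\best(P,z)$, and it needs no background process.
If $u\ge2$, it answers $V+\ED(P_u,z)$, where $V$ belongs to the cut just before $z$.
It answers $\infty$ if no such value is available or if the sum exceeds $k$.

\section{Correctness of the algorithm}

Whp all calls to $\Dec$, to the CKP algorithm and to the stored strings are answered correctly in all runs. Assume this.
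Then every finite answer is the cost of some alignment of $P$ with a suffix of the text.
For $u\ge2$, it aligns $S_1$ with a suffix of $S'_1$, each inner segment $S_j$ with $S'_j$, and $S_v$ with $z$.
So no answer is too small.

Fix a text position $\ell$, and let $y$ be a suffix of $T[1,\ell]$ closest to $P$.
Suppose that $d=\ED(P,y)\le k$. We show that a run answers $d$ with probability at least $1/2$.

By items 2 and 3 of Lemma~\ref{l-decomp}, the following holds with probability at least $9/10$.
The run is not abandoned, and $y$ decomposes into blocks $y_1,\dots,y_u$ with $\sum_j\ED(P_j,y_j)=d$.
Moreover, the last $u$ blocks of $T[1,\ell]$ are $B',y_2,\dots,y_u$, where $B'$ has $y_1$ as a suffix.
If $u=1$, then $y$ is a suffix of the current block and the answer is $d$.

Let $u\ge2$. The blocks $B'$ and $y_u$ have length at least $5W-k\ge4W$, so they are long.
For $1<j<u$, the threshold $\theta$ separates $|P_j|$ from $|y_j|$ with probability at most $\ED(P_j,y_j)/W$.
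The sum of these probabilities is at most $k/W\le1/10$.
If no pair is separated, the segments correspond as well.
That is, the text ends with segments $S'_1=B',S'_2,\dots,S'_{v-1}$ followed by $y_u$, and
\begin{equation}\label{e-sum}
\best(P_1,B')+\sum_{j=2}^{v-1}\ED(S_j,S'_j)+\ED(P_u,y_u)\le d .
\end{equation}

The encoder is independent of the segments, and equal segments have equal codes.
So at the end of $\code(S'_{v-1})$ the expected number of mismatches, other than the one at $\bot$, is at most $(\Lambda+1)k$.
With probability at least $9/10$ there are at most $K$ mismatches in total, and the CKP algorithm reports them.
Then $V$ equals the first two terms of~\eqref{e-sum}.
It is available at most $4W$ symbols after its cut, hence in time, as $|y_u|\ge4W$.
So the run answers at most $d$, and therefore exactly $d$.

Thus a run succeeds with probability at least $1/2$.
With $c\log n$ runs and a union bound over $\ell$, whp all answers are correct.

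\section{Time complexity of the algorithm}

A symbol arrival takes time $\OO(k)$, by Lemmas~\ref{l-online} and~\ref{l-decomp}.
This includes the $2k+1$ new entries of the dynamic program for $P_u$.

Consider the background work for one epoch.
Computing the encodings takes time $\OO(Wk)+kb^{O(1)}$, which is $\OO(Wk)$ by~\eqref{e-b} and $W\ge k$.
One of any two consecutive segments has length at least $W$, so $O(1)$ segments end in the epoch.
Sending a code to the CKP algorithm takes time $\OO(M\sqrt K)$, which is $\OO(Wk)$ as $K=\OO(k^2)$.
There are at most $K$ mismatches, and we call $\Dec$ only on nonzero differences, so computing $V$ takes time $\OO(Kk)=\OO(Wk)$.
We spread all this work evenly over $W$ arriving symbols.
The worst-case time per symbol is therefore $\OO(k)$, also for all runs together.

\section{Space complexity of the algorithm}

A run stores $P_1$, $P_u$ and the current block in space $\OO(D)$, and a buffer of $O(W)$ entries.
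The dynamic programs take space $\OO(k)$.
The encoder takes space $kb^{O(1)}$, including its random seeds.
The CKP algorithm and the decoder take space $\OO(K)$.
As $D$, $W$ and $K$ are all $kb^{O(1)}$, the $O(\log n)$ runs use $kb^{O(1)}$ bits in total.
This completes the proof of Theorem~\ref{t-main}.

\end{document}
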